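\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\X}{\widetilde{\mathcal{X}}}
\DeclareMathOperator{\cp}{Cap}

\title{The limit shape of a Wiener sausage with unusually small capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every dimension $d\ge4$, a Brownian motion folds into a deterministic shape when the capacity of its Wiener sausage is conditioned to be at most $b<1$ times its mean. Up to a shift, the rescaled occupation measure converges to $\psi_b^2\,\dd x$, where $\psi_b$ is a rescaled ground state of the Friedberg--Lee--Sirlin system. We also find the limits of the equilibrium measure and of the path at a typical time. For $d\le6$ the path spends all its time in the fold, while for $d\ge7$ this fails above a threshold in $b$. For the associated Gibbs measure we find the limit at every noncritical coupling, and show that the folding transition is continuous for $d=4$ and discontinuous for $d\ge5$. The main tool is a comparison principle for the ground states, which proves their uniqueness in all dimensions $d\ge3$.
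\end{abstract}

\maketitle

\section{Introduction}

\subsection{Capacity of the Wiener sausage}

Let $W$ be a Brownian motion in $\R^d$, $d\ge4$, and let $\cW_t$ be the closed unit neighborhood of $W[0,t]$. The Newtonian capacity of $\cW_t$ measures how easily a second Brownian path intersects it. More precisely, let $p_s$ be the transition density and $G=\int_0^\infty p_s\,\dd s$. A Brownian motion started at $x$ hits a compact set $A$ with probability $Ge_A(x)$, where $e_A$ is the \emph{equilibrium measure} of $A$, and $\cp(A)$ is the mass of $e_A$. With $\kappa_t:=\EE\cp(\cW_t)$, there is $c_d\in(0,\infty)$ such that\footnote{For $d=4$ this is the main result of \cite{ASS}. For $d\ge5$ it follows from the subadditive ergodic theorem; $c_d>0$ because the normalized occupation measure, averaged over unit balls, has expected energy $O(1/t)$.}
\begin{equation}\label{eq:lln}
\frac{\cp(\cW_t)}{\kappa_t}\to1\ \text{ in probability},\qquad
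\kappa_t\sim\begin{cases}c_4\,t/\log t,& d=4,\\ c_d\,t,& d\ge5.\end{cases}
\end{equation}
We ask what the path looks like on the event
\[
\cC_t:=\{\cp(\cW_t)\le b\,\kappa_t\},\qquad 0<b<1 .
\]

Questions of this type have been answered for local functionals of the path. Park \cite{Park} showed that Brownian motions conditioned on large intersection local times have occupation measures converging, up to shifts, to the square of a Gagliardo--Nirenberg optimizer; that paper names the capacity among the related models. For the volume of the sausage, van den Berg, Bolthausen and den Hollander \cite{BBH} found the cost of a downward deviation and proposed the ``Swiss cheese'' picture. For the lattice version, Erhard and Poisat \cite{EP} proved uniqueness of the optimal profile, and convergence of a skeleton of the walk to it, for almost every deviation in a certain range.

The capacity is nonlocal, and the existing work concerns random walks. Asselah and Schapira \cite{AS} found the order of the cost for $d\ge5$ (up to a logarithm for $d=6$). For $d=5$ and $d\ge7$ they showed that the walk folds into a region whose capacity is comparable to that of a ball of equal volume. Adhikari and Okada \cite{AO} and Adhikari and Park \cite{AP} obtained exact constants for $d=4,5$ when the deviation is much smaller than the mean. These results do not identify a limit shape.

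To state ours, set
\[
N=\kappa_t^{1/(d-2)},\qquad T=\frac t{N^2},\qquad B_s=\frac{W_{N^2s}}N,\qquad
A_t=\frac{\cW_t}N,\qquad L_t=\frac1T\int_0^T\delta_{B_s}\,\dd s .
\]
Then $B$ is a standard Brownian motion and $\cC_t=\{\cp(A_t)\le b\}$. The time horizon $T$ has order $\log t$ for $d=4$ and $t^{(d-4)/(d-2)}$ for $d\ge5$. Write $\cE(f)=\frac12\|\nabla f\|_2^2$. For a finite measure $\mu$ with a density, define the \emph{deficit}
\begin{equation}\label{eq:D}
\cD(\mu)=\sup_{h\in\dot H^1(\R^d)}\Big\{\int(2h-h^2)\,\dd\mu-\cE(h)\Big\}.
\end{equation}
We denote the maximizer by $h_\mu$, and identify measures with their densities. The quantity $\mu(\R^d)-\cD(\mu)$ is the scattering length of $\mu$; see \cite{KL}. The relevant variational problem is
\begin{equation}\label{eq:I}
I(b)=\inf\big\{\cE(\psi):\ \psi\in H^1(\R^d),\ \psi\ge0,\ \|\psi\|_2\le1,\ \cD(\psi^2)\ge1-b\big\}.
\end{equation}

\begin{theorem}\label{thm:shape}
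Let $d\ge4$ and $0<b<1$. Up to shifts, \eqref{eq:I} has a unique minimizer $\psi_b$, which we may take to be smooth, positive and radially decreasing. Put $v_b=1-h_{\psi_b^2}$, and let $X_t$ be a measurably chosen maximizer of $x\mapsto\int\psi_b^2(y-x)L_t(\dd y)$. Conditioned on $\cC_t$,
\[
L_t(X_t+\cdot)\to\psi_b^2\,\dd x\qquad\text{and}\qquad e_{A_t}(X_t+\cdot)\to v_b\psi_b^2\,\dd x
\]
vaguely, in probability.
\end{theorem}

The second limit shows that the equilibrium measure is spread through the whole fold rather than over its surface. The mass $m_b:=\|\psi_b\|_2^2$ is the fraction of time spent in the fold. When $m_b=1$, both limits hold weakly.

\begin{theorem}\label{thm:mass}
If $d\in\{4,5,6\}$, then $m_b=1$ and $\psi_b$ decays exponentially for every $b$. If $d\ge7$, there is $b_*\in(0,1)$ such that the same holds for $b<b_*$, while for $b\ge b_*$,
\[
m_b=\frac{1-b}{1-b_*},\qquad \psi_b(x)=\ell^{-1}\psi_{b_*}(x/\ell)\ \text{ with }\ell=m_b^{1/(d-2)},\qquad \psi_b(x)\asymp|x|^{2-d}\ \text{ as }|x|\to\infty.
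\]
\end{theorem}

Next we describe the motion. Fix $\tau>0$. Let $Y$ be the stationary solution of $\dd Y_s=\nabla\log\psi_b(Y_s)\,\dd s+\dd W_s$, with marginal $\psi_b^2/m_b$. Let $\mathbb Q_b$ be the law of $(Y_s-Y_0)_{s\le\tau}$ and $\mathbb W$ the Wiener measure on $C[0,\tau]$.

\begin{theorem}\label{thm:path}
Let $S$ be uniform on $[0,T-\tau]$ and independent of $B$. Conditioned on $\cC_t$, the law of $(B_{S+s}-B_S)_{s\le\tau}$ converges in total variation to $m_b\mathbb Q_b+(1-m_b)\mathbb W$.
\end{theorem}

We also consider, for $u>0$, the Gibbs measure
\[
\dd\widehat\PP_t=\frac1{Z_t}\exp\{-uT\cp(A_t)\}\,\dd\PP .
\]
It is the annealed law of a sausage that avoids independent Brownian interlacements \cite{Sz} of intensity $uT/\kappa_t$. Its lattice analog was proposed in \cite{AS} as a model of a polymer in a melt, where the existence of a phase transition for $d\ge5$ was noted.

\begin{theorem}\label{thm:gibbs}
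Let $d\ge4$ and $u_c=\inf_{0<b<1}I(b)/(1-b)$. Then $0<u_c<\infty$, and the following limits hold in $\widehat\PP_t$-probability.
\begin{enumerate}
\item If $u<u_c$, then $\cp(A_t)\to1$ and $\sup_xL_t(\{y:|y-x|\le1\})\to0$.
\item If $u>u_c$, there is $b=b(u)\in(0,1)$ with $m_b=1$ such that $\cp(A_t)\to b$ and $L_t(X_t+\cdot)\to\psi_b^2\,\dd x$ weakly.
\end{enumerate}
As $u\downarrow u_c$, $b(u)$ tends to $1$ if $d=4$ and stays bounded away from $1$ if $d\ge5$.
\end{theorem}

\begin{remark*}
We do not treat the lattice walk, the regime $b=b_t\to1$, the critical coupling $u=u_c$, or the law of the center $X_t$. For the last question in the Coulomb model, see \cite{BKM}.
\end{remark*}

\subsection{Uniqueness of ground states}

The main difficulty is uniqueness. After scaling, the Euler--Lagrange equations of \eqref{eq:I} are
\begin{equation}\label{eq:FLS}
\Delta\phi=(v^2-1+\omega)\phi,\qquad \Delta v=\phi^2v\qquad\text{in }\R^d,
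\end{equation}
with $\omega\in[0,1)$. This is the soliton system of Friedberg, Lee and Sirlin \cite{FLS} with vanishing self-interaction, studied in the physics literature in, e.g., \cite{LR}. We call a radial $C^2$ solution a \emph{ground state} if $\phi,v>0$, $\phi\in H^1(\R^d)$ and $v\to1$ at infinity. To a ground state we associate
\[
\lambda(\omega)=\frac{\|\nabla\phi\|_2^2}{\|\phi\|_2^2},\qquad D(\omega)=\frac{\int(1-v)\phi^2}{\int\phi^2}.
\]

\begin{theorem}\label{thm:unique}
Let $d\ge3$. For each $\omega\in[0,1)$ there is at most one ground state, and there is none if $\omega=0$ and $d\le6$. On the set of $\omega$ admitting a ground state, $\lambda(\omega)/(1-\omega)$ is nondecreasing and, for $\omega>0$, $\lambda(\omega)/\omega$ is nonincreasing. If $d\ge4$, then $D(\omega)$ is strictly increasing.
\end{theorem}

We are not aware of an earlier uniqueness theorem for \eqref{eq:FLS}. The results used for other models do not apply. The theorem of Serrin and Tang \cite{ST}, on which \cite{EP} relies, concerns a scalar equation. In Lieb's theorem for the Choquard equation \cite{Lieb}, scaling removes the frequency, whereas $\omega$ cannot be scaled out of \eqref{eq:FLS}. Moreover, uniqueness for each $\omega$ is not enough for us, since the Lagrange multiplier is not known in advance. The monotonicity statements determine it.

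The proof has two steps. We first show that $H(r)=-r\phi'(r)/\phi(r)$ is increasing. This quantity is familiar from Kwong's work \cite{Kwong}, and we control it with a Pohozaev-type function, a device common for scalar equations \cite{SW}. We then dilate one ground state until its function $H$ touches that of another, in the spirit of the sliding method \cite{BN}. The new ingredient is a Riccati comparison for the second components, which shows that the two Schr\"odinger potentials cross exactly once. This rules out touching.

\subsection{LDP for occupation measures}\label{subsec:ldp}

To pass from the variational problem to the path, we follow the scheme of \cite{Park}, which combines an exponential approximation with the compactification of Mukherjee and Varadhan \cite{MV}.

Let $\X$ be the set of at most countable collections $\xi=\{\widetilde\alpha_i\}$ of translation orbits of nonzero measures with total mass at most one. A probability measure $\mu$ gives the singleton $\widetilde\mu$. The topology is generated by the maps $\xi\mapsto\sum_i\int f\,\dd\alpha_i^{\otimes k}$, where $k\ge2$ and $f(x_1,\dots,x_k)$ is continuous, invariant under diagonal shifts, and tends to $0$ as $\max|x_i-x_j|\to\infty$. We use the following results of \cite{MV}; see also \cite[Section~3]{Park}.
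\begin{enumerate}
\item[(MV1)] $\X$ is compact and metrizable.
\item[(MV2)] $\widetilde L_t$ satisfies a large deviation principle (LDP) at speed $T$. The good rate function is $\cI(\xi)=\sum_i\cE(\psi_i)$ if $\alpha_i=\psi_i^2\dd x$ with $0\le\psi_i\in H^1$ for all $i$, and $\infty$ otherwise.
\item[(MV3)] If $\widetilde\mu_j\to\{\widetilde\alpha\}$, then along a subsequence $\mu_j(x_j+\cdot)=\alpha_j+\beta_j$ for some shifts $x_j$, where $\alpha_j\to\alpha$ weakly and the largest $\beta_j$-mass of a unit ball tends to $0$.
\end{enumerate}
For $\cI(\xi)<\infty$, put $\cD(\xi)=\sum_i\cD(\alpha_i)$. The probabilistic input to our theorems is the following.

\begin{proposition}\label{prop:ldp}
The pair $(\widetilde L_t,\cp(A_t))$ satisfies an LDP in $\X\times[0,\infty)$ at speed $T$. The good rate function equals $\cI(\xi)$ at $(\xi,y)$ if $\cI(\xi)<\infty$ and $y=1-\cD(\xi)$, and is infinite otherwise.
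\end{proposition}

The scattering length appears for the same reason as in the homogenization of perforated domains \cite{CM}: many small sets act together like a killing potential. Here the small sets are short pieces of the sausage. Cutting the path into blocks is also the starting point of \cite{BBH,AS}.

\subsection{Outline and notation}

The argument is divided as follows.
\begin{enumerate}
\item Section~\ref{sec:approx} approximates the capacity by a smoothed deficit of $L_t$.
\item Section~\ref{sec:ldp} deduces Proposition~\ref{prop:ldp}.
\item Section~\ref{sec:unique} proves Theorem~\ref{thm:unique}. It can be read on its own.
\item Section~\ref{sec:var} solves \eqref{eq:I}, and Section~\ref{sec:conv} proves the limit theorems.
\end{enumerate}

We write $|\mu|$ for total mass, $\langle\mu,G\nu\rangle=\iint G(x-y)\mu(\dd x)\nu(\dd y)$, and $\|\mu\|_G^2=\langle\mu,G\mu\rangle$. The norm $\|\cdot\|_{BL}$ is dual to $1$-Lipschitz functions bounded by $1$. For $0<\epsilon<1$ we split
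\[
G=G_\epsilon+g_\epsilon,\qquad G_\epsilon=\int_\epsilon^\infty p_s\,\dd s,\qquad g_\epsilon=\int_0^\epsilon p_s\,\dd s .
\]
The kernel $G_\epsilon$ is bounded, Lipschitz and positive definite, and $\|g_\epsilon\|_1=\epsilon$. Capacity is monotone and subadditive, $Ge_A\le1$, and $Ge_A=1$ on $A$ when $A$ is a compact union of closed balls. The constants $c,C>0$ depend only on $d$ unless indicated.

\section{Exponential approximation}\label{sec:approx}

\subsection{The deficit and its smoothing}

\begin{lemma}\label{lem:D}
Let $\mu,\mu'$ be nonzero finite measures with densities. The maximizer $h=h_\mu$ exists and is unique, and $0<h\le1$. With $v=1-h$,
\[
h=G(v\mu),\qquad \cE(h)=\int vh\,\dd\mu,\qquad \cD(\mu)=\int h\,\dd\mu\in(0,|\mu|),
\]
\begin{equation}\label{eq:dual}
\cD(\mu)=\min_{0\le w\le1}\Big\{\int(1-w)^2\dd\mu+\|w\mu\|_G^2\Big\},\quad\text{attained at }w=v.
\end{equation}
Moreover, $\cD(\mu+\mu')>\cD(\mu)+\cD(\mu')$, and $\cD(c\mu)\ge c^2\cD(\mu)$ for $0<c<1$.
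\end{lemma}

\begin{proof}
Truncating $h$ to $[0,1]$ does not decrease the functional in \eqref{eq:D}. Weak compactness and strict concavity then give a unique maximizer. It solves $-\frac12\Delta h=v\mu$, which gives the first three identities. Also $v\mu\ne0$, since otherwise $h=0$ and $v=1$. For \eqref{eq:dual}, combine $\|w\mu\|_G^2\ge2\int wh\,\dd\mu-\cE(h)$ with $(1-w)^2+2wh\ge2h-h^2$; both are equalities for $w=v$.

Let $h'=h_{\mu'}$. Testing $\cD(\mu+\mu')$ with $h\vee h'$ gives strict superadditivity, since $\cE(h\vee h')=\cE(h)+\cE(h')-\cE(h\wedge h')$ and $h\wedge h'>0$. Testing $\cD(c\mu)$ with $ch$ gives the last claim.
\end{proof}

For an arbitrary finite measure $\mu$, define
\[
\cF_\epsilon(w,\mu)=\int(1-w)^2\dd\mu+\langle w\mu,G_\epsilon(w\mu)\rangle,\qquad
\cD_\epsilon(\mu)=\min_{0\le w\le1}\cF_\epsilon(w,\mu).
\]
This is a strictly convex problem in $L^2(\mu)$. Its minimizer $w$ is characterized by the first equation in
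\begin{equation}\label{eq:kkt}
w=\big(1-G_\epsilon(w\mu)\big)_+,\qquad \cD_\epsilon(\mu)=\int(1-w)\,\dd\mu,
\end{equation}
and the second follows from the first. We use \eqref{eq:kkt} to extend $w$ to $\R^d$. If $|\mu|\le2$, the extension is $C_\epsilon$-Lipschitz. For any Lipschitz $w:\R^d\to[0,1]$ and $|\mu|,|\mu'|\le2$,
\begin{equation}\label{eq:BL}
|\cF_\epsilon(w,\mu)-\cF_\epsilon(w,\mu')|\le C_\epsilon(1+\operatorname{Lip}w)\|\mu-\mu'\|_{BL}.
\end{equation}

\subsection{Approximating the capacity}

\begin{lemma}\label{lem:expmom}
For every $\gamma>0$, $\limsup_{s\to\infty}\EE\exp\{\gamma\cp(\cW_s)/\kappa_s\}<\infty$.
\end{lemma}

\begin{proof}
The variable $\cp(\cW_1)$ is at most $C$ times one plus the number of successive exits from unit balls before time $1$. It therefore has all exponential moments. Let $k=\lceil\sqrt s\,\rceil$ and $Z=\cp(\cW_k)$. Subadditivity and convexity give $\EE e^{Z/k}\le C$. As $k/\kappa_s\to0$, for large $s$ we get
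\[
\EE e^{\gamma Z/\kappa_s}\le1+\gamma\kappa_k/\kappa_s+C(\gamma k/\kappa_s)^2 .
\]
Now $\cp(\cW_s)$ is at most a sum of $k$ independent copies of $Z$. By \eqref{eq:lln}, $k\kappa_k/\kappa_s$ and $k^3/\kappa_s^2$ are bounded, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $\delta,\epsilon\in(0,1)$. There are events $\Omega_t$ with $\limsup_{t\to\infty}T^{-1}\log\PP(\Omega_t^c)\le\log(6\epsilon^\delta)$ on which the following holds. First,
\begin{equation}\label{eq:upper}
\cp(A_t)\le1-\cD_\epsilon(L_t)+o(1).
\end{equation}
Second, there is a measure $e'$ on $A_t$ with $\|e'-L_t\|_{BL}\le2\delta+o(1)$ such that for every Lipschitz $w:\R^d\to[0,1]$,
\begin{equation}\label{eq:lower}
\|e_{A_t}-we'\|_G^2\le\cp(A_t)-1+\cF_\epsilon(w,L_t)+4\delta+o(1).
\end{equation}
The terms $o(1)$ are deterministic and depend only on $\epsilon$ and on a bound for $\operatorname{Lip}w$.
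\end{lemma}

\begin{proof}
\emph{Step 1: blocks.} Let $n=\lceil T\log T\rceil$, $\eta=T/n$ and $s_i=(i-1)\eta+\eta^2$. For $1\le i\le n$, let $K_i'$ and $K_i$ be the closed $1/N$-neighborhoods of $B[(i-1)\eta,s_i]$ and $B[s_i,i\eta]$. Together these sets cover $A_t$. By scaling and \eqref{eq:lln}, in probability,
\[
n\cp(K_i)\to1,\qquad n\cp(K_i')\to0,\qquad \operatorname{diam}K_i\to0.
\]
For $d=4$ this uses $\log(N^2\eta^2)\sim\log t$.

Call $i$ \emph{regular} if $|n\cp(K_i)-1|\le\rho$ and $\operatorname{diam}K_i\le\rho$. Here $\rho=\rho_t\le1$ tends to $0$ so slowly that this has probability tending to $1$. Let $e_i=e_{K_i}$ if $i$ is regular and $e_i=0$ otherwise, and put $e=\sum_ie_i$. Note that $|e_i|\le2/n$.

The variables
\[
Y_i=n\cp(K_i')+(1+n\cp(K_i))\mathbf 1_{\{i\text{ not regular}\}}
\]
are i.i.d.\ and tend to $0$ in probability. Since $\cp(K_i')$ is stochastically smaller than $\cp(K_i)$, Lemma~\ref{lem:expmom} gives $\EE e^{Y_1}\to1$. Put $\rho'=\max\{2\log\EE e^{Y_1},(\log T)^{-1/2}\}$, which tends to $0$. The event $\Omega'=\{\sum_iY_i\le n\rho'\}$ fails with probability at most $\exp(-\frac12T\sqrt{\log T})$. On $\Omega'$ we have
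\begin{equation}\label{eq:close}
\|e-L_t\|_{BL}\le C(\rho+\rho'+\eta)=o(1).
\end{equation}

\emph{Step 2: the upper bound.} Work on $\Omega'$, and let $w$ be the minimizer for $\cD_\epsilon(e)$. If $i$ is regular and $x\in K_i$, then $g_\epsilon e_i(x)=1-G_\epsilon e_i(x)\ge1-C_\epsilon/n$. Hence, by \eqref{eq:kkt},
\[
G(we)(x)\ge g_\epsilon(we_i)(x)+G_\epsilon(we)(x)\ge w(x)+G_\epsilon(we)(x)-o(1)\ge1-o(1).
\]
Integrate this against the equilibrium measure of the union $K$ of the regular $K_i$. We obtain
\[
(1-o(1))\cp(K)\le\int w\,\dd e=|e|-\cD_\epsilon(e).
\]
The remaining sets have total capacity at most $\rho'$. Now \eqref{eq:upper} follows from \eqref{eq:BL} and \eqref{eq:close}.

\emph{Step 3: short-range interactions.} Define
\[
Z_i=\min\Big\{1,\ n\sum_{j<i}\langle e_j,g_\epsilon e_i\rangle\Big\},\qquad k=\lceil1/\eta\rceil+1,
\]
and let $(\mathcal G_s)$ be the filtration of $B$, trivial for $s\le0$. The measure $e_i$ is the translate by $B_{s_i}$ of a measure independent of $\mathcal G_{s_i}$. So for $j\eta\le s<s_i$,
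\[
\EE\big[\langle e_j,g_\epsilon e_i\rangle\,\big|\,\mathcal G_s\big]\le4n^{-2}\|p_{s_i-s}*g_\epsilon\|_\infty .
\]
For $j\le i-k$, take $s=(i-k)\eta$; then $s_i-s\ge1$ and the norm is at most $\epsilon$. For the other $j<i$, take $s=(i-1)\eta$; the norm is at most $G_{\eta^2}(0)=C\eta^{2-d}$. Therefore, for large $t$,
\[
\EE[Z_i\mid\mathcal G_{(i-k)\eta}]\le4\epsilon+Ck\eta^{2-d}/n\le5\epsilon,
\qquad\text{and so}\qquad \EE[\epsilon^{-Z_i}\mid\mathcal G_{(i-k)\eta}]\le6.
\]
The variable $Z_i$ is $\mathcal G_{i\eta}$-measurable. Iterating along each residue class of $i$ modulo $k$, and averaging over the classes by Jensen's inequality, gives $\EE\epsilon^{-\frac1k\sum_iZ_i}\le6^{n/k+1}$. Thus $\Omega''=\{\sum_iZ_i\le\delta n\}$ fails with probability at most $6(6\epsilon^\delta)^{n/k}$. Since $n/k\sim T$, the event $\Omega_t=\Omega'\cap\Omega''$ has the required probability.

\emph{Step 4: the lower bound.} Work on $\Omega_t$. Let $J=\{i:Z_i<1\}$ and $e'=\sum_{i\in J}e_i$. Then
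\[
|e-e'|\le2\delta,\qquad \sum_{i,j\in J,\ i\ne j}\langle e_j,g_\epsilon e_i\rangle\le2\delta .
\]
Since $g_\epsilon e_i\le1$ and $2w(x)w(y)\le w(x)^2+w(y)^2$, we also have $\langle we_i,g_\epsilon(we_i)\rangle\le\int w^2\dd e_i$. Using $Ge_{A_t}=1$ on $A_t$,
\[
\|e_{A_t}-we'\|_G^2=\cp(A_t)-2\int w\,\dd e'+\|we'\|_G^2\le\cp(A_t)-|e'|+\cF_\epsilon(w,e')+2\delta .
\]
Finally $\cF_\epsilon(w,e')\le\cF_\epsilon(w,e)$, so \eqref{eq:BL} and \eqref{eq:close} give \eqref{eq:lower}.
\end{proof}

\section{LDP for occupation measures: Proof of Proposition~\ref{prop:ldp}}\label{sec:ldp}

For $\xi\in\X$, put $\cD_\epsilon(\xi)=\sum_i\cD_\epsilon(\alpha_i)$.

\begin{lemma}\label{lem:cont}
The function $\cD_\epsilon$ is continuous on $\X$. As $\epsilon\to0$, it converges to $\cD$ uniformly on each sublevel set of $\cI$. In particular, $\cD$ is continuous on these sets.
\end{lemma}

\begin{proof}
Let $|\mu|\le1$ and $\zeta=1/(1+G_\epsilon(0))$. The operator $w\mapsto G_\epsilon(w\mu)$ on $L^2(\mu)$ is self-adjoint with spectrum in $[0,G_\epsilon(0)]$. Hence
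\[
\Psi(w)=\big(w+\zeta(1-w-G_\epsilon(w\mu))\big)_+
\]
is a contraction of $L^2(\mu)$ with ratio $1-\zeta$. It preserves $\{0\le w\le1\}$, and by \eqref{eq:kkt} its fixed point is the minimizer for $\cD_\epsilon(\mu)$.

Replace $x_+$ in $\Psi$ by a polynomial $\pi:[-1,1]\to[0,1]$ with $\pi(1)=1$ and $|\pi(x)-x_+|\le\delta$, for example a Bernstein polynomial. Let $w_j$ be the $j$-th iterate of the modified map, started from $1$. Then
\[
\Big|\cD_\epsilon(\mu)-\int(1-w_j)\,\dd\mu\Big|\le\big((1-\zeta)^j+\delta/\zeta\big)|\mu| .
\]
Expand the polynomials. The integral becomes a finite linear combination, with coefficients independent of $\mu$, of terms $\int f\,\dd\mu^{\otimes k}$. Each $f$ is a product of kernels $G_\epsilon$ over the edges of a tree on $k$ vertices, and $k\ge2$ because $\pi(1)=1$. These $f$ are among the test functions that define the topology of $\X$. Summing over the components of $\xi$ shows that $\cD_\epsilon$ is a uniform limit of continuous functions.

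Now let $\mu=\psi^2\dd x$ with $\psi\in H^1$ and $|\mu|\le1$. By \eqref{eq:dual}, $\cD_\epsilon(\mu)\le\cD(\mu)$. Let $w$ be the minimizer for $\cD_\epsilon(\mu)$, and test \eqref{eq:dual} with $w\mathbf 1_{\{\psi^2\le R\}}$. With the Gagliardo--Nirenberg bound $\int\psi^{2+4/d}\le C\cE(\psi)$, this gives
\[
\cD(\mu)-\cD_\epsilon(\mu)\le\mu(\psi^2>R)+R\epsilon|\mu|\le CR^{-2/d}\cE(\psi)+R\epsilon|\mu| .
\]
Sum over components and take $R=\epsilon^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ldp}]
Use \eqref{eq:upper}, and \eqref{eq:lower} with the minimizer for $\cD_\epsilon(L_t)$. For every $\delta\in(0,1)$ they give
\[
\lim_{\epsilon\to0}\limsup_{t\to\infty}\frac1T\log\PP\big(|\cp(A_t)-1+\cD_\epsilon(L_t)|>5\delta\big)=-\infty .
\]
So the images of $\widetilde L_t$ under the continuous maps $\xi\mapsto(\xi,1-\cD_\epsilon(\xi))$ are exponentially good approximations of $(\widetilde L_t,\cp(A_t))$. These maps converge uniformly on sublevel sets of $\cI$. These are the hypotheses of the approximate contraction principle \cite[Theorem~4.2.23]{DZ}, which transfers the LDP (MV2) through the limiting map $\xi\mapsto(\xi,1-\cD(\xi))$.
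\end{proof}

\section{Uniqueness of ground states: Proof of Theorem~\ref{thm:unique}}\label{sec:unique}

In this section $d\ge3$, and radial functions are written as functions of $r=|x|$. For a ground state, put
\[
E=1-\omega,\qquad U=v^2-E,\qquad H=-r\phi'/\phi .
\]
The function $r^{d-1}v'=\int_0^r\phi^2v\,s^{d-1}\dd s$ increases to a limit $a\in(0,\infty)$. Thus $v'>0$ and $1-v\sim ar^{2-d}/(d-2)$, and $U$ increases to $\omega$. Also $U(0)<0$, since otherwise $\phi$ would be increasing. The first equation of \eqref{eq:FLS} reads
\begin{equation}\label{eq:H}
rH'=H(H-d+2)-r^2U .
\end{equation}

\subsection{A single ground state}

\begin{lemma}\label{lem:H}
We have $H'>0$ on $(0,\infty)$, $H\sim-U(0)r^2/d$ as $r\to0$, and $H/r\to\sqrt\omega$ as $r\to\infty$. If $\omega=0$, then $d\ge7$ and
\begin{equation}\label{eq:tail}
d-2-H(r)\sim\frac{a\,r^{4-d}}{(d-2)(d-3)}\qquad(r\to\infty).
\end{equation}
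Moreover,
\begin{equation}\label{eq:poho}
\frac2{d-2}\|\nabla\phi\|_2^2=\|\nabla v\|_2^2=\int v(1-v)\phi^2,\qquad D(\omega)=\omega+\frac{d-4}{d-2}\lambda(\omega).
\end{equation}
\end{lemma}

\begin{proof}
Define
\begin{align*}
K&=r^{d-1}\phi^2H'=r^d(\phi'^2-U\phi^2)+(d-2)r^{d-1}\phi\phi',\\
R&=r^dv'^2+2r^{d-1}Uv'/v=r^{d-1}(v'/v)(2U+rvv').
\end{align*}
Differentiating and using \eqref{eq:FLS} gives
\begin{gather}
K'=-2r^{d-1}\phi^2(U+rvv'),\qquad (r^dv'^2)'=-(d-2)r^{d-1}v'^2+2r^d\phi^2vv',\label{eq:K}\\
(K+R)'=r^{d-1}v'^2\big(4-d+2E/v^2\big).\label{eq:P}
\end{gather}
Since $\phi\in H^1$, both $K'$ and $K/r$ are integrable at infinity, so $K(\infty)=0$. Hence $K+R$ vanishes at $0$ and tends to $2a\omega\ge0$ at infinity. The last factor in \eqref{eq:P} is strictly decreasing, so $K+R$ first increases and then decreases, where a phase may be absent. It follows that $K+R>0$ on $(0,\infty)$. If $\omega=0$ and $d\le6$, the factor is positive everywhere, which contradicts the limit $2a\omega=0$.

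At any point where $K\le0$ we therefore have $R>0$. Then $2U+rvv'>0$, so $U+rvv'>0$, and $K'<0$ by \eqref{eq:K}. Thus $K$ would decrease strictly from that point on, contradicting $K(\infty)=0$. This proves $H'>0$. The behavior of $H$ at $0$ is immediate from \eqref{eq:FLS}.

Let $\omega>0$. The positive function $z=H/r$ solves $z'=z^2-(d-1)z/r-U$. If $z$ exceeded $\sqrt\omega+\delta$ at a large radius, it would blow up. If it were below $\sqrt\omega-\delta$, it would reach zero. Hence $z\to\sqrt\omega$.

Let $\omega=0$. Then $r^2U\to0$, and since $H$ is positive, increasing and finite, \eqref{eq:H} forces $H\to d-2$. So $\phi$ is regularly varying with index $2-d$. By \eqref{eq:H}, $((d-2-H)\phi)'=rU\phi$. Karamata's theorem now gives
\[
(d-2-H)\phi=-\int_r^\infty sU\phi\,\dd s\sim-\frac{r^2U\phi}{2d-6},
\]
which is \eqref{eq:tail}.

Finally, test the two equations \eqref{eq:FLS} with $\phi$ and $1-v$. This gives $\|\nabla\phi\|_2^2=-\int U\phi^2$ and $\|\nabla v\|_2^2=\int v(1-v)\phi^2$. Integrating the two identities \eqref{eq:K} yields $(d-2)\|\nabla v\|_2^2=2\|\nabla\phi\|_2^2$. The formula for $D$ follows from $\|\nabla\phi\|_2^2-\|\nabla v\|_2^2=\int(1-v-\omega)\phi^2$.
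\end{proof}

\subsection{The comparison principle}

\begin{lemma}\label{lem:compare}
Let $(\phi_i,v_i)$, $i=1,2$, be ground states with parameters $\omega_i$. Suppose that $s_0>0$ satisfies $s_0^2E_2\ge E_1$ and $s_0^2\omega_2\ge\omega_1$. Then $H_2(s_0r)\ge H_1(r)$ for all $r>0$.
\end{lemma}

\begin{proof}
If $\omega_2=0$, then $\omega_1=0$. So by Lemma~\ref{lem:H}, $\sigma(r)=H_2^{-1}(H_1(r))/r$ is well defined. It extends continuously to $[0,\infty]$, with
\[
\sigma(0)^2=\frac{U_1(0)}{U_2(0)},\qquad
\sigma(\infty)=\begin{cases}\sqrt{\omega_1/\omega_2},&\omega_2>0,\\ (a_2/a_1)^{1/(d-4)},&\omega_2=0.\end{cases}
\]
Suppose that $s:=\max\sigma>s_0$. We show that $\sigma<s$ on all of $[0,\infty]$, which is a contradiction.

Write $(\phi,v)=(\phi_1,v_1)$, $\widetilde\phi(r)=s\phi_2(sr)$ and $\widetilde v(r)=v_2(sr)$. Then $\Delta\widetilde v=\widetilde\phi^2\widetilde v$ and $\Delta\widetilde\phi=\widetilde U\widetilde\phi$, where $\widetilde U=s^2(\widetilde v^2-E_2)$. Since $H_2(sr)\ge H_1(r)$, the ratio
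\[
\beta=\widetilde\phi^2/\phi^2\quad\text{is nonincreasing.}
\]
Let $k=s^2E_2-E_1>0$, $V=\sqrt{v^2+k}$ and $f=\log(s\widetilde v/V)$. Then $\widetilde U-U_1=s^2\widetilde v^2-V^2$ has the same sign as $f$. Since $1+k=s^2-(s^2\omega_2-\omega_1)$, we have $f(\infty)\ge0$.

\emph{Step 1: $f$ first increases and then decreases.} Put
\[
q=v'/v,\qquad \rho=\frac{\widetilde v'/\widetilde v}{q},\qquad m=\frac{v^2}{V^2}.
\]
The function $m$ takes values in $(0,1)$ and is strictly increasing, with $m'=2qm(1-m)$. Also $V'/V=mq$, so $f'=q(\rho-m)$. From $q'=\phi^2-(d-1)q/r-q^2$ and its analog for $\widetilde v$, we obtain
\begin{equation}\label{eq:riccati}
\rho'=\frac{\phi^2}{q}(\beta-\rho)+q\rho(1-\rho),\qquad\rho(0+)=\beta(0),
\end{equation}
and $\Delta V/V=m\phi^2+m(1-m)q^2$.

As $\beta-m$ is strictly decreasing, there is $r_1\in[0,\infty]$ with $\beta>m$ on $(0,r_1)$ and $\beta<m$ on $(r_1,\infty)$. Fix $r_0\in(0,r_1)$ and let $m_0=m(r_0)$. On $[0,r_0]$ we have $\beta>m_0$. Thus $\rho$ starts above $m_0$, and by \eqref{eq:riccati}, $\rho'>0$ at any point of $(0,r_0]$ where $\rho=m_0$. So $\rho$ cannot reach $m_0$, and $\rho(r_0)>m(r_0)$. Hence $f'>0$ on $(0,r_1)$.

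On $(r_1,\infty)$, consider $\Gamma=r^{d-1}\widetilde vVf'=r^{d-1}(\widetilde v'V-\widetilde vV')$. It satisfies
\[
\Gamma'=r^{d-1}\widetilde vV\big((\beta-m)\phi^2-m(1-m)q^2\big)<0 .
\]
Hence there is $r_2\in[0,\infty]$ with $f'>0$ on $(0,r_2)$ and $f'<0$ on $(r_2,\infty)$. If $r_2<\infty$, then $\Gamma(\infty)<0$.

\emph{Step 2: no touching.} The Wronskian
\[
\Theta=r^{d-1}(\widetilde\phi'\phi-\widetilde\phi\phi')=-r^{d-2}\phi\widetilde\phi\,\big(H_2(sr)-H_1(r)\big)
\]
satisfies $\Theta'=r^{d-1}\phi\widetilde\phi\,(\widetilde U-U_1)$. It vanishes at $0$, and also at infinity because $\Theta$ and $\Theta'$ are integrable. Since $f$ is not constant, it must take both signs. Together with Step 1 and $f(\infty)\ge0$, this shows that $f(0)<0$ and that $f$ changes sign exactly once.

Consequently $\Theta<0$ on $(0,\infty)$, that is, $\sigma<s$ there. The inequality $f(0)<0$ says $s^2U_2(0)<U_1(0)$, so $\sigma(0)<s$. If $\omega_2>0$, then $\sigma(\infty)\le s_0<s$. If $\omega_2=0$, then $f(\infty)=0$. As $f$ is positive somewhere, $r_2<\infty$, and so
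\[
0>\Gamma(\infty)=s^{3-d}a_2-s^{-1}a_1 .
\]
This again gives $\sigma(\infty)<s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Nonexistence is part of Lemma~\ref{lem:H}. If $\omega_1=\omega_2$, apply Lemma~\ref{lem:compare} with $s_0=1$ in both directions to get $H_1=H_2$. Then $\phi_1/\phi_2$ is constant. The first equation of \eqref{eq:FLS} gives $v_1=v_2$, and the second gives $\phi_1=\phi_2$.

Next, let $s_0$ be as in Lemma~\ref{lem:compare} and $\widetilde\phi=\phi_2(s_0\,\cdot)$. The operator $-\Delta+U_1$ is nonnegative, since it annihilates $\phi_1>0$. Both $-U_1$ and $\widetilde\phi^2/\phi_1^2$ are nonincreasing in $r$. Chebyshev's correlation inequality for the measure $\phi_1^2\,\dd x$ therefore gives
\[
s_0^2\lambda(\omega_2)=\frac{\int|\nabla\widetilde\phi|^2}{\int\widetilde\phi^2}\ge\frac{-\int U_1\widetilde\phi^2}{\int\widetilde\phi^2}\ge\frac{-\int U_1\phi_1^2}{\int\phi_1^2}=\lambda(\omega_1).
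\]
For $\omega_1<\omega_2$ take $s_0^2=E_1/E_2$, and for $\omega_1>\omega_2>0$ take $s_0^2=\omega_1/\omega_2$. This proves both monotonicity statements for $\lambda$. Finally, $\lambda(\omega)<1-\omega$, and by \eqref{eq:poho},
\[
1-D(\omega)=(1-\omega)\Big(1-\frac{d-4}{d-2}\cdot\frac{\lambda(\omega)}{1-\omega}\Big).
\]
For $d\ge4$ the second factor is positive and nonincreasing, so $D$ is strictly increasing.
\end{proof}

\section{The variational problem: Proof of Theorem~\ref{thm:mass}}\label{sec:var}

We return to $d\ge4$ and write $M(\psi)=\|\psi\|_2^2$. By a \emph{dilation} of $\psi$ we mean $\ell^{-1}\psi(\cdot/\ell)$. It multiplies $M$ and $\cD$ by $\ell^{d-2}$, and $\cE$ by $\ell^{d-4}$.

\begin{lemma}\label{lem:min}
The minimum of $\cI$ over $\{\xi\in\X:\cD(\xi)\ge1-b\}$ equals $I(b)\in(0,\infty)$. It is attained only at one point $\xi_b$, the orbit of $\psi_b^2\,\dd x$, and $\cD(\xi_b)=1-b$. The infimum over $\{\cD>1-b\}$ is also $I(b)$. The function $\psi_b$ is smooth, positive and radially decreasing. For some $\theta>0$ and $\omega\in[0,1)$,
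\begin{equation}\label{eq:scale}
\psi_b(x)=\sqrt\theta\,\phi(\sqrt{2\theta}\,x),\qquad v_b(x)=v(\sqrt{2\theta}\,x),
\end{equation}
where $(\phi,v)$ is the ground state with parameter $\omega$. If $\omega>0$, then $m_b=1$.
\end{lemma}

\begin{proof}
\emph{Existence.} For $\psi\ne0$ and $\psi_s=s^{d/2}\psi(s\,\cdot)$, we have $M(\psi_s)=M(\psi)$, $\cE(\psi_s)=s^2\cE(\psi)$ and
\[
\cD(\psi_s^2)=\max_h\Big\{\int(2h-h^2)\psi^2-s^{2-d}\cE(h)\Big\}.
\]
This increases strictly with $s$ and tends to $M(\psi)$. So the constraint can be met at finite cost. By (MV1), (MV2) and Lemma~\ref{lem:cont}, the minimum $I^*$ over $\X$ is attained, and hence positive.

We will use the following observation:
\begin{equation}\label{eq:star}
\cI(\xi)\le I^*\quad\Longrightarrow\quad\cD(\xi)\le1-b .
\end{equation}
Otherwise, multiplying all components by some $c<1$ would keep the constraint, by Lemma~\ref{lem:D}, and lower $\cI$ below $I^*$. In particular, every minimizer has $\cD=1-b$.

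Replacing two components $\psi_1^2,\psi_2^2$ by their sum does not increase $\cI$, by the convexity inequality for gradients, and strictly increases $\cD$. So by \eqref{eq:star} every minimizer is a singleton $\psi^2\dd x$, and $I^*=I(b)$. Using $\psi_s$ with $s\downarrow1$ gives the claim about $\{\cD>1-b\}$.

\emph{Symmetry.} Let $h=h_{\psi^2}$, and let $\psi^*,h^*$ be the symmetric decreasing rearrangements. The P\'olya--Szeg\H o and Hardy--Littlewood inequalities give $\cE(\psi^*)\le I(b)$ and
\[
\cD(\psi^{*2})\ge\int(2h^*-h^{*2})\psi^{*2}-\cE(h^*)\ge\int(2h-h^2)\psi^2-\cE(h)=1-b .
\]
By \eqref{eq:star}, both inequalities are equalities. Thus $h^*=h_{\psi^{*2}}$ and $\cE(h^*)=\cE(h)$.

The function $1-h^*\ge0$ is not identically zero and solves a linear radial equation whose coefficient is locally bounded for $r>0$. It is therefore positive for $r>0$, and Newton's theorem gives $(h^*)'<0$ there. The theorem of Brothers and Ziemer \cite{BZ} says that equality in the P\'olya--Szeg\H o inequality forces $h$ to be a translate of $h^*$ when the critical set of $h^*$ is null. After a shift, $h=h^*$. Since $2h-h^2$ is strictly radially decreasing, equality in the Hardy--Littlewood inequality forces $\psi=\psi^*$ \cite[Theorem~3.4]{LL}.

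\emph{The equations.} Keep $h$ fixed. Then $\psi$ minimizes $\cE$ subject to $M(\psi)\le1$ and $\int(2h-h^2)\psi^2\ge1-b+\cE(h)$. The gradients of the two constraints are linearly independent, since $h$ is strictly decreasing. So there are $\theta,\nu\ge0$, with $\nu=0$ if $M(\psi)<1$, such that
\begin{equation}\label{eq:EL}
-\tfrac12\Delta\psi+\nu\psi=\theta(2h-h^2)\psi,\qquad -\tfrac12\Delta h=(1-h)\psi^2 .
\end{equation}
Testing with $\psi$ shows that $\theta>\nu$. Put $\omega=\nu/\theta$. By elliptic regularity and the strong maximum principle, $\psi$ and $1-h$ are smooth and positive. The scaling \eqref{eq:scale} turns them into a ground state, and
\begin{equation}\label{eq:ratios}
\cD(\psi^2)=D(\omega)M(\psi),\qquad \cE(\psi)=\theta\lambda(\omega)M(\psi).
\end{equation}

\emph{Uniqueness.} Suppose two minimizers have parameters $\omega_1<\omega_2$. The second has mass $1$ and the first has mass at most $1$. By \eqref{eq:ratios}, $D(\omega_1)\ge1-b=D(\omega_2)$, contradicting Theorem~\ref{thm:unique}. So all minimizers have the same $\omega$. By Theorem~\ref{thm:unique} again, after centering they are dilations of one another. They have the same deficit, so they coincide.
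\end{proof}

We also need a bound on the deficit. Let $h=h_{\psi^2}$ and $p=\max\{2d/(d-2),\,d/2\}$. Since $h\le1$, Sobolev's inequality gives $\|h\|_p^p\le C\cE(h)^{d/(d-2)}$. The H\"older and Gagliardo--Nirenberg inequalities then give
\begin{equation}\label{eq:GN}
\cD(\psi^2)=\int h\psi^2\le C\,\cE(h)^{\frac d{p(d-2)}}\,\cE(\psi)^{\frac d{2p}}M(\psi)^{1-\frac d{2p}} .
\end{equation}
As $\cE(h)\le\cD(\psi^2)$, it follows that
\begin{equation}\label{eq:Ilow}
I(b)\ge c(1-b)^\gamma,\qquad \gamma=\max\Big\{\frac2{d-2},\frac{d-4}{d-2}\Big\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
If $\omega>0$, then $m_b=1$, and $\psi_b$ decays exponentially by Lemma~\ref{lem:H}. This is always the case for $d\le6$. Let $d\ge7$.

We first show that $m_b\le C(1-b)$ for $b\ge\frac12$. Dilating $\psi_{1/2}$ gives $I(b)\le C(1-b)^{(d-4)/(d-2)}$. Let $\psi$ be the dilation of $\psi_b$ with $\cD(\psi^2)=1$, and let $h=h_{\psi^2}$. Then $\cE(\psi)\le C$ and $\cE(h)\le1$, while \eqref{eq:GN} with $p=d/2$ gives $\cE(h)\ge c$.

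The pair $(\psi,h)$ solves \eqref{eq:EL} with a new $\theta$. By \eqref{eq:poho}, $2\cE(\psi)=(d-2)\theta\,\cE(h)$, so $\theta\le C$. For radial functions the energy bounds imply $\psi(r),h(r)\le Cr^{-(d-2)/2}$. Hence $\Delta\psi/\psi\ge-4\theta h\ge-Cr^{-(d-2)/2}$. The function $H=-r\psi'/\psi$ is increasing, so \eqref{eq:H} yields
\[
H(d-2-H)\le Cr^{-(d-6)/2}.
\]
Thus $H$ avoids $[1,d-3]$ on $[r_0,\infty)$, for some $r_0$ depending only on $d$. It cannot stay below $1$, because $\psi\in L^2$. So $H>d-3$ and $\psi(r)\le Cr^{3-d}$ for $r\ge r_0$. Since $2(d-3)>d$, we conclude that $m_b/(1-b)=M(\psi)\le C$.

For $b$ close to $1$ we therefore have $m_b<1$, so a ground state with $\omega=0$ exists. Define $b_*=1-D(0)\in(0,1)$. If the parameter of $\psi_b$ is positive, then $1-b=D(\omega)>D(0)$, so $b<b_*$. If it is zero, then $m_b=(1-b)/(1-b_*)\le1$, so $b\ge b_*$. In the second case $\psi_b$ is a dilation of $\psi_{b_*}$, and its decay follows from \eqref{eq:tail}.
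\end{proof}

\section{Weak convergence: Proof of Theorems~\ref{thm:shape}, \ref{thm:path} and \ref{thm:gibbs}}\label{sec:conv}

\begin{lemma}\label{lem:center}
Let $\mu_j$ be probability measures with $\widetilde\mu_j\to\xi_b$, and let $x_j$ maximize $x\mapsto\int\psi_b^2(y-x)\mu_j(\dd y)$. Then $\mu_j(x_j+\cdot)\to\psi_b^2\,\dd x$ vaguely, and $\cF_\epsilon(v_b,\mu_j(x_j+\cdot))\to\cF_\epsilon(v_b,\psi_b^2)$.
\end{lemma}

\begin{proof}
The functions $1-v_b$ and $G_\epsilon$ vanish at infinity. So by (MV3), any subsequence has a further subsequence along which both limits hold with some shifts $x_j'$. Recentered at $x_j'$, the function being maximized converges uniformly to $\psi_b^2*\psi_b^2$. This limit vanishes at infinity and is maximal only at $0$. Hence $x_j-x_j'\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
The claims about $\psi_b$ are in Lemma~\ref{lem:min}. That lemma and Proposition~\ref{prop:ldp} give
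\begin{equation}\label{eq:rate}
\PP(\cC_t)=e^{-T(I(b)+o(1))}.
\end{equation}
If a closed set $F$ omits $\xi_b$, compactness and uniqueness give $\inf\{\cI(\xi):\xi\in F,\ \cD(\xi)\ge1-b\}>I(b)$. Hence $\widetilde L_t\to\xi_b$ in conditional probability, and Lemma~\ref{lem:center} gives the limit of $L_t(X_t+\cdot)$.

Fix $\delta\in(0,1)$ and choose $\epsilon$ with $\log(6\epsilon^\delta)<-I(b)$. By \eqref{eq:rate}, the event $\Omega_t$ of Lemma~\ref{lem:approx} has conditional probability tending to $1$. Apply \eqref{eq:lower} with $w=v_b(\cdot-X_t)$. By Lemma~\ref{lem:center} and \eqref{eq:dual}, in conditional probability,
\[
\cF_\epsilon(w,L_t)\to\cF_\epsilon(v_b,\psi_b^2)\le\cD(\psi_b^2)=1-b.
\]
Since $\cp(A_t)\le b$, we get $\|e_{A_t}-we'\|_G^2\le5\delta$ with conditional probability tending to $1$.

For $\varphi\in C_c^\infty$ and a signed measure $\mu$ of finite energy, $|\int\varphi\,\dd\mu|\le\cE(\varphi)^{1/2}\|\mu\|_G$. Together with $\|e'-L_t\|_{BL}\le2\delta+o(1)$, this shows that $\int\varphi(y-X_t)\,e_{A_t}(\dd y)$ is within $C_{\varphi,b}\sqrt\delta$ of $\int\varphi\,v_b\psi_b^2$, again with conditional probability tending to $1$. Let $\delta\to0$.
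\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
Write $\psi=\psi_b$. By Lemma~\ref{lem:H} and \eqref{eq:EL}, $\nabla\psi/\psi$ and $\Delta\psi/\psi$ are bounded. For $\delta\ge0$, let $\psi^\delta=\psi+\delta$ and $V_\delta=\Delta\psi/(2\psi^\delta)$. Let $\mathbb Q^\delta_y$ be the law of the increments of the diffusion with drift $\nabla\log\psi^\delta$ started at $y$. On $[0,s]$ its density with respect to Wiener measure is
\begin{equation}\label{eq:girs}
\frac{\psi^\delta(y+B_s)}{\psi^\delta(y)}\exp\Big\{-\int_0^sV_\delta(y+B_r)\,\dd r\Big\}.
\end{equation}
Let $\Phi$ be a measurable function on $C[0,\tau]$ with $|\Phi|\le1$. Put $\Phi_s=\Phi(B_{s+\cdot}-B_s)$ and $\Phi^\delta(y)=\int\Phi\,\dd\mathbb Q_y^\delta$. All estimates below are uniform in $\Phi$.

Fix $\eta>0$ and set $\gamma=\eta^2/(16\tau)$. As $\delta\to0$, $\int V_\delta\psi^2\to-I(b)$. Take any $\delta>0$ so small that $\int V_\delta\psi^2<-I(b)+\gamma$. For $x\in\R^d$, define the events
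\[
F_x=\Big\{\int V_\delta(y-x)L_t(\dd y)\le-I(b)+\gamma\Big\},\qquad
F_x'=\Big\{\Big|\int_0^{T-\tau}\big(\Phi_s-\Phi^\delta(B_s-x)\big)\dd s\Big|>\eta T\Big\}.
\]
Under $\mathbb Q_{-x}^\delta$, the integrand in $F_x'$ is $\mathcal G_{s+\tau}$-measurable, bounded by $2$, and centered given $\mathcal G_s$. Apply the Azuma--Hoeffding bound along each progression $s+\tau\mathbb N$, and average over $s\in[0,\tau]$ by Jensen's inequality. This gives $\mathbb Q_{-x}^\delta(F_x')\le2e^{-2\gamma T}$. By \eqref{eq:girs},
\begin{equation}\label{eq:bad}
\PP(F_x\cap F_x')\le C_{\delta,b}\,e^{-T(I(b)+\gamma)}.
\end{equation}

Let $\widehat X$ be $X_t$ rounded to the grid $T^{-1}\mathbb Z^d$. The function $V_\delta$ is continuous and vanishes at infinity. So by Theorem~\ref{thm:shape}, with conditional probability tending to $1$, $F_{\widehat X}$ occurs and $\widehat X$ is within distance $2$ of $B[0,T]$. Also $\PP(\sup_{s\le T}|B_s|>T^2/2)\le Ce^{-cT^3}$, so we may assume $|\widehat X|\le T^2$. Sum \eqref{eq:bad} over these $O(T^{3d})$ grid points and use \eqref{eq:rate}. We obtain $\PP(F'_{\widehat X}\mid\cC_t)\to0$, and hence
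\[
\Big|\EE[\Phi_S\mid\cC_t]-\EE\Big[\int\Phi^\delta(y-\widehat X)L_t(\dd y)\,\Big|\,\cC_t\Big]\Big|\le\eta+o(1).
\]

By \eqref{eq:girs} and Scheff\'e's lemma, in total variation on $[0,\tau]$ the law $\mathbb Q_y^\delta$ is continuous in $y$, tends to $\mathbb W$ as $|y|\to\infty$, and tends to $\mathbb Q_y^0$ as $\delta\to0$. By the first two facts, the functions $\Phi^\delta-\int\Phi\,\dd\mathbb W$ form a relatively compact subset of $C_0(\R^d)$. Theorem~\ref{thm:shape} then shows that the second expectation converges, uniformly in $\Phi$, to
\[
\int\Phi^\delta\psi^2+(1-m_b)\int\Phi\,\dd\mathbb W .
\]
Let $\delta\to0$ and then $\eta\to0$. Since $\int\Phi^0\psi^2=m_b\int\Phi\,\dd\mathbb Q_b$, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gibbs}]
By \eqref{eq:Ilow}, $0<u_c<\infty$. The function $y\mapsto-uy$ is continuous and bounded above on $[0,\infty)$. By Proposition~\ref{prop:ldp} and Varadhan's lemma, under $\widehat\PP_t$ the pair $(\widetilde L_t,\cp(A_t))$ concentrates on the points $(\xi,1-\cD(\xi))$ for which $\xi$ attains
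\[
F(u)=\max_{\cI(\xi)<\infty}\{u\cD(\xi)-\cI(\xi)\}.
\]
Every nonempty $\xi$ of finite rate has $0<\cD(\xi)<1$ and $\cI(\xi)\ge u_c\cD(\xi)$. So for $u<u_c$ the only maximizer is the empty collection, and (1) follows.

Let $u>u_c$, so that $0<F(u)\le u-u_c$. By Lemma~\ref{lem:min}, every maximizer is $\xi_b$ for some $b$. We must have $m_b=1$, since otherwise a dilation with $\ell>1$ would increase $u\cD-\cE$. Varying $\psi$ with $h$ fixed shows that \eqref{eq:EL} holds with $\theta=u$. By \eqref{eq:ratios} and \eqref{eq:poho},
\begin{equation}\label{eq:F}
\frac{F(u)}u=D(\omega)-\lambda(\omega)=\omega-\frac2{d-2}\lambda(\omega).
\end{equation}
In particular $\omega>0$. Since $\lambda(\omega)/\omega$ is nonincreasing, the right side is strictly increasing in $\omega$ where it is positive. So $u$ determines $\omega$, and hence $b=1-D(\omega)$. The maximizer is unique, and Lemma~\ref{lem:center} gives (2).

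If $d\ge5$, the exponent $\gamma$ in \eqref{eq:Ilow} is less than $1$. Then $u(1-b)>I(b)$ implies $1-b(u)\ge(c/u)^{1/(1-\gamma)}$. If $d=4$, then $D(\omega)=\omega$. So by Lemma~\ref{lem:min} a ground state exists for every $\omega\in(0,1)$, and \eqref{eq:poho} gives $\lambda(\omega)<\omega$. The right side of \eqref{eq:F} is thus positive and increasing on all of $(0,1)$. Since $F(u)\to0$ as $u\downarrow u_c$, we conclude that $1-b(u)=\omega\to0$.
\end{proof}

\end{document}
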